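\documentclass[a4paper,reqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,tikz-cd}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Ex}[equation]{Example}
\newtheorem{Par}[equation]{}
\setlist[enumerate]{label=\normalfont(\alph*),itemsep=0pt}
\setlist[itemize]{itemsep=0pt}

\newcommand{\Str}{\mathbf{Str}}
\newcommand{\Cat}{\mathbf{Cat}}
\newcommand{\Aff}{\mathbf{Aff}}
\newcommand{\Fin}{\mathbf{Fin}}
\newcommand{\A}{\mathbf A}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\QQ}{\mathbf Q}
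\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\KK}{\mathbf K}
\newcommand{\Sp}{\mathbb S}
\newcommand{\sA}{\mathscr A}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
\newcommand{\sE}{\mathscr E}
\newcommand{\sR}{\mathscr R}
\newcommand{\et}{{\operatorname{\acute et}}}
\DeclareMathOperator{\PSh}{PSh}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\mn}{min}
\DeclareMathOperator*{\colim}{colim}

\title{\textbf{The inverse problem for exodromy}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Constructible sheaves on a stratified real or complex variety are representations of its exit path $\infty$-category, which is finite by a theorem of Haine--Porta--Teyssier. We determine which finite $\infty$-categories arise in this way. Over $\CC$, they are the layered ones whose M\"obius function vanishes on all non-invertible arrows. Over $\RR$, vanishing is replaced by a parity condition. Thus Sullivan's local Euler characteristic conditions are the only restrictions on the stratified homotopy type of a variety, beyond finiteness. We also describe all stratified \'etale fundamental categories of complex varieties, and show that each of them is a tame fundamental category in every characteristic.
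\end{abstract}

\section*{Introduction}

Let $X$ be a variety over $\KK = \RR$ or $\CC$, stratified by a Zariski continuous map to a finite poset $S$. Here a variety is any separated scheme of finite type. The exodromy correspondence identifies $S$-constructible sheaves on $X(\KK)$ with functors out of an $\infty$-category $\Pi(X)$ of exit paths. It has a conservative functor to $S$, and an $\infty$-category with such a functor is called an \emph{$S$-stratified homotopy type}. By \cite{HPT}, the type $\Pi(X)$ is \emph{finite}: it is obtained from a finite simplicial set $K \to S$ by inverting the edges in the fibres. The inverse problem asks which finite types are of the form $\Pi(X)$.

If $\sC$ is presented by $K$ and $f$ is a non-invertible arrow of $\sC$, set
\[
\mu(f) = \sum_\sigma (-1)^{\dim \sigma},
\]
where $\sigma$ runs over the nondegenerate simplices of $K$ whose edge from the first to the last vertex is isomorphic to $f$. This does not depend on $K$ (Lemma~\ref{Lem homology}), and for a poset it is the usual M\"obius function. Our main results are the following.

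\begin{thm}\label{thm C}
An $S$-stratified homotopy type is the exit path $\infty$-category of a stratified complex variety if and only if it is finite and $\mu(f) = 0$ for every non-invertible arrow $f$.
\end{thm}

\begin{thm}\label{thm R}
An $S$-stratified homotopy type is the exit path $\infty$-category of a stratified real variety if and only if it is finite and, for all $s < t$ in $S$ and every object $x$ over $s$, the sum $\sum_f \mu(f)$ is even. Here $f$ runs over the isomorphism classes of arrows with source isomorphic to $x$ and target over $t$.
\end{thm}

In both cases the variety can be taken to be affine and defined over $\QQ$. Theorem~\ref{thm C} has the following consequences:
\begin{itemize}
\item A finite complex is homotopy equivalent to the link of a closed subvariety in a complex variety if and only if each of its components has Euler characteristic $0$. For instance, every closed manifold of odd dimension occurs. The homotopy types of the subvariety and of its complement can be prescribed at the same time.
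\item For every finite type $\sC$, the product of $\sC$ with a circle comes from a complex variety. In contrast, a non-discrete poset never does.
\item The stratified \'etale homotopy type of a complex variety is the profinite completion of $\Pi(X)$ \cite[\S12.6]{BGH}, so the theorem also lists all of these.
\end{itemize}

The obstruction disappears upon truncation. For the fundamental categories $\Pi_1^\et(X,S)$ and $\Pi_1^t(X,S)$ of \cite{vDdB}, we get:

\begin{thm}\label{thm tame}
Let $C$ be a finitely presented category with a conservative functor to $S$ that is bijective on objects. Over every algebraically closed field, there is an $S$-stratified affine variety $X$ with connected strata such that $\Pi_1^t(X,S)$ is the profinite completion of $C$. Conversely, for every $S$-stratified complex variety $X$ with connected strata, $\Pi_1^\et(X,S)$ is of this form.
\end{thm}

\subsection*{Idea of the proof}

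Necessity follows quickly from Sullivan's theorem that the link of a point in a complex (resp.\ real) variety has zero (resp.\ even) Euler characteristic \cite{Sul}. The work lies in the converse, which we outline over $\CC$.

A finite type is built from points and copies of $[1] = \{0<1\}$, the exit path category of the half-line $[0,\infty)$. The half-line has no algebraic model. It is approximated by $(\A^N,0)$, whose link is a sphere of dimension $2N-1$. But attempting to kill the unwanted spheres in the same way only produces new ones in higher degree. We get around this using the zigzag
\[
\{1\} \times \A^1 \longrightarrow \A^2 \longleftarrow \A^1 \times \Gm \longrightarrow \A^1,
\]
where $\A^2$ has closed stratum $\{xy = 0\}$. The backwards map becomes an equivalence once the closed strata are collapsed to points. The result is a self-map of $(\A^1,0)$ that has degree $0$ on the link, which is an algebraic substitute for $z \mapsto |z|$. The argument then has three steps:
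\begin{itemize}
\item In a homotopy theory $\sE_S$ of stratified varieties, $(\A^\infty,0)$ is a retract of $(\A^1,0)$ (Proposition~\ref{Prop polar}).
\item Consequently $\Pi$ has a colimit-preserving section $e$, which takes finite types to retracts of varieties. By Mather's trick \cite{Mat}, it takes their products with a circle to varieties (Theorem~\ref{Thm section}).
\item A finite type with $\mu = 0$ can be built from points and such products by finite colimits (Theorem~\ref{Thm main}).
\end{itemize}
The last step is modelled on Asimov's round handle decompositions \cite{Asi}, and is an unstable analogue of Thomason's criterion for membership in a dense subcategory \cite{Tho}. The use of $\A^\infty \setminus \{0\}$ as a contractible object is familiar from \cite{MV}.

\subsection*{Comparison with earlier work}

Without a stratification the inverse problem is easy: a finite simplicial complex is homotopy equivalent to the union of the complex affine spans of its simplices. For stratified topological spaces it is solved by Haine's stratified homotopy hypothesis \cite{Hai}, and finiteness questions in that setting are studied by Volpe \cite{Vol}. Theorems~\ref{thm C} and~\ref{thm R} are converses to the combination of \cite{HPT} and \cite{Sul}.

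The closest algebraic results concern fundamental groups. Simpson \cite{Sim} realises every finitely presented group by an irreducible variety, and Kapovich--Koll\'ar \cite{KK} realise it by the link of an isolated singularity; see \cite{Kol} for a survey, including the realisation of dual complexes. Those varieties are more special than ours. On the other hand, we prescribe the full homotopy types of all strata and links, together with the way they fit together.

For real algebraic sets \emph{up to homeomorphism}, Sullivan's condition is not sufficient. Further obstructions were found by Akbulut--King \cite{AK} and McCrory--Parusi\'nski \cite{MP}. By Theorem~\ref{thm R}, none of them restricts the exit path $\infty$-category.

This paper was prompted by van Dobben de Bruyn's Galois theory for constructible sheaves \cite{vDdB}, which attaches a category to a fixed stratification without any regularity hypothesis. That generality is essential here. Our varieties are usually reducible and singular, and the stratifications are not Whitney. We do not classify the types of smooth or proper varieties, and in positive characteristic we prove only the existence statement of Theorem~\ref{thm tame}.

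\section{Stratified homotopy types}

Throughout, $S$ is a finite poset, whose open subsets are the upward closed ones. A \emph{chain} is a nonempty totally ordered subset, and $\sd S$ is the poset of chains. We write $\Sp^k$ for the $k$-sphere, with $\Sp^{-1} = \varnothing$.

\begin{Par}\label{Par Str}
Let $\Str_S \subseteq (\Cat_\infty)_{/S}$ be the full subcategory of conservative functors $\sC \to S$. The fibres $\sC_s$ are spaces, called the \emph{strata}. The inclusion has a left adjoint $K \mapsto \langle K \rangle$, which inverts the arrows in the fibres. A monotone map $g \colon S \to T$ gives a colimit-preserving functor $g_! \colon \Str_S \to \Str_T$, which inverts the arrows in the fibres over $T$.

The subcategory $\Str_S$ is closed under colimits. Indeed, an arrow of a colimit is a composite of arrows coming from the terms, and a composite lies in a fibre only if all its factors do. In particular, the product $\Str_S \times \Str_T \to \Str_{S \times T}$ preserves colimits in each variable.

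We use two descriptions of $\Str_S$.
\begin{enumerate}
\item\label{item decollage} It is the localisation of the $\infty$-category $\PSh(\sd S)$ of presheaves of spaces at the spine inclusions
\[
\{s_0 < s_1\} \amalg_{\{s_1\}} \cdots \amalg_{\{s_{n-1}\}} \{s_{n-1} < s_n\} \to \{s_0 < \cdots < s_n\},
\]
and the localisation takes a chain $I$ to $I \subseteq S$ \cite[Thm.\ 2.7.4]{BGH}. In particular, $\Str_{[1]}$ is the $\infty$-category of spans of spaces $\sC_0 \leftarrow \Map([1],\sC) \to \sC_1$. The middle term is the \emph{link}.
\item\label{item JK} It is presented by a simplicial model structure on simplicial sets over $S$. The cofibrations are the monomorphisms, the weak equivalences are the maps inverted by $\langle - \rangle$, and the fibrant objects are the quasicategories that are conservative over $S$ \cite{Hai}.
\end{enumerate}
\end{Par}

\begin{Def}
An object of $\Str_S$ is \emph{finite} if it is equivalent to $\langle K \rangle$ for a finite simplicial set $K$ over $S$. A \emph{cell attachment} is a pushout along the projection $\Sp^{k-1} \times J \to J$, where $k \geq 0$ and $J$ is either a \emph{point} $\{s\}$ or an \emph{edge} $\{s<t\}$. The resulting map from $J$ to the pushout is the \emph{characteristic map}. An object is \emph{cellular} if it is obtained from $\varnothing$ by finitely many cell attachments.
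\end{Def}

\begin{Lemma}\label{Lem cellular}
Cellular objects are closed under finite colimits, and every finite object is cellular.
\end{Lemma}

\begin{proof}
Suppose $\sC$ has a cell filtration $\varnothing = \sC^0 \to \cdots \to \sC^n = \sC$. The fold map $\sC \amalg \sC \to \sC$ is the composite of the maps $\sC \amalg_{\sC^{i-1}} \sC \to \sC \amalg_{\sC^i} \sC$. If the $i^{\text{th}}$ cell is $\Sp^{k-1} \times J \to J$, then the $i^{\text{th}}$ of these maps is a pushout of $\Sp^k \times J \to J$. Hence any pushout $\sD \amalg_\sC \sD'$ is obtained from $\sD \amalg \sD'$ by finitely many cell attachments, which proves the first statement.

Chains are cellular by \ref{Par Str}\ref{item decollage}. For $\Delta^n \to S$, the object $\langle \Delta^n \rangle$ is the image chain. The second statement follows by induction on the dimension and the number of nondegenerate simplices of $K$.
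\end{proof}

\begin{Par}
Fix a quasicategory $\sC \in \Str_S$, elements $s<t$ of $S$, and a map of simplicial sets $K \to \sC$. Consider the normalised chain complex
\[
C_*\big(K_{[s,t]},\ K_{(s,t]} \cup K_{[s,t)};\ \QQ\big),
\]
where subscripts denote preimages of intervals in $S$. It has a basis of the nondegenerate simplices that start over $s$ and end over $t$. The \emph{class} of such a simplex is the isomorphism class, in the arrow category of $\sC$, of its edge from the first to the last vertex.

Edges in a fibre become invertible in $\sC$, so a face that still starts over $s$ and ends over $t$ has the same class. The complex is therefore a direct sum indexed by classes. We write $C_*(K,f)$ for the summand belonging to an arrow $f$ over $s<t$.
\end{Par}

\begin{Lemma}\label{Lem homology}
The functor $C_*(-,f)$ takes weak equivalences to quasi-isomorphisms. The induced functor $(\Str_S)_{/\sC} \to D(\QQ)$ preserves finite colimits.
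\end{Lemma}

\begin{proof}
Construct a fibrant replacement $K \to K'$ in two steps. First glue a copy of the nerve of the contractible groupoid on two objects along every edge in a fibre, and then fill inner horns. The map to $\sC$ extends to $K'$ because $\sC$ is fibrant. The first step does not change $C_*(-,f)$. Filling an inner horn adds a simplex and one of its inner faces, and these have the same edge from the first to the last vertex. So the quotient complex is zero or acyclic. Hence $C_*(K,f) \to C_*(K',f)$ is a quasi-isomorphism.

It remains to treat a weak equivalence between fibrant objects. This is a simplicial homotopy equivalence over $S$. A homotopy over $S$ moves each edge through isomorphic edges, so the homotopy inverse and the prism operators of the homotopies respect classes. We get a chain homotopy equivalence on $C_*(-,f)$.

Finally, $C_*(-,f)$ preserves $\varnothing$, monomorphisms, and pushouts of simplicial sets, which gives the last statement.
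\end{proof}

\begin{Def}
For a finite object $\sC$ and a non-invertible arrow $f$, let $\mu(f)$ be the Euler characteristic of the homology of $C_*(\sC,f)$. By Lemma~\ref{Lem homology}, it is given by the formula in the introduction for any finite presentation $K$.
\end{Def}

The complex $C_*(-,f)$ vanishes on points. On an edge $g \colon J \to \sC$, it has Euler characteristic $-1$ if $g \cong f$, and it vanishes otherwise. Suppose that the edge cells in a cell filtration of $\sC$ are $\Sp^{k_i-1} \times J_i \to J_i$, with characteristic maps $g_i \colon J_i \to \sC$. Then Lemma~\ref{Lem homology} gives
\begin{equation}\label{Eq mu cells}
\mu(f) = \sum_{i \,:\, g_i \cong f} (-1)^{k_i+1}.
\end{equation}

\begin{Ex}\label{Ex two strata}
An object $Z \leftarrow M \to U$ of $\Str_{[1]}$ is the double mapping cylinder $Z \amalg_M (M \times [1]) \amalg_M U$. It is finite if $Z$, $M$, and $U$ are homotopy equivalent to finite complexes, and the converse holds by Lemma~\ref{Lem cellular}. Classes of non-invertible arrows $f$ correspond to components $M_f$ of the link, and $\mu(f) = -\chi(M_f)$.
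\end{Ex}

\section{Exit paths of varieties}

\begin{Par}\label{Par exit}
We recall what we need from \cite[\S0.3--0.4]{HPT}. For an $S$-stratified variety $X$ over $\KK$, the object $\Pi(X) \in \Str_S$ is functorial in stratified maps. Its fibre over $s$ is the homotopy type of $X_s(\KK)$. Coarsening the stratification along $g \colon S \to T$ has the effect of applying $g_!$. The same holds for any space with a refinement that is conical and has locally contractible strata. For such a conical stratification, $\Pi$ is Lurie's simplicial set of exit paths.

The space $X(\KK)$ is an open union of open simplices of a finite simplicial complex, compatibly with the strata and with any finite collection of subvarieties \cite{Hir}. The stratification by these simplices is conical, and its exit path category is the poset $P$ of these simplices \cite[Thm.\ A.6.10]{HA}. Thus
\begin{equation}\label{Eq triangulation}
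\Pi(X) \simeq \langle P \rangle.
\end{equation}
Suppose $S = [1]$. Writing $P$ as the colimit of its chains identifies the link of $\Pi(X)$ with the nerve of the poset of chains meeting both strata. This is the boundary of a regular neighbourhood of the closed stratum in the nerve of $P$, so it is the link of $X_0$ in $X$ in the usual sense.
\end{Par}

\begin{Lemma}\label{Lem Pi}
Let $X$ and $Y$ be stratified varieties over $\KK$.
\begin{enumerate}
\item\label{item closed} If $X$ is the union of closed subvarieties $X'$ and $X''$, then $\Pi(X') \amalg_{\Pi(X' \cap X'')} \Pi(X'') \to \Pi(X)$ is an equivalence.
\item\label{item Kunneth} The map $\Pi(X \times Y) \to \Pi(X) \times \Pi(Y)$ is an equivalence. In particular, $\Pi$ inverts the projection $X \times \A^n \to X$, where $\A^n$ has one stratum.
\end{enumerate}
\end{Lemma}

\begin{proof}
For \ref{item closed}, triangulate compatibly with $X'$ and $X''$. Then $P$ is a union of two downward closed subsets, so its nerve is the union of their nerves. Now use \eqref{Eq triangulation}. For \ref{item Kunneth}, the product of the stratifications by simplices is conical. Lurie's simplicial set commutes with products, and so does localisation of $\infty$-categories.
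\end{proof}

\begin{Prop}\label{Prop necessary}
Let $X$ be a stratified variety over $\KK$. Then $\Pi(X)$ satisfies the condition of Theorem~\ref{thm C} if $\KK = \CC$, and that of Theorem~\ref{thm R} if $\KK = \RR$.
\end{Prop}

\begin{proof}
We use the finite presentation \eqref{Eq triangulation}. An interval $[\sigma,\tau]$ in $P$ is a Boolean lattice, so the alternating count of chains from $\sigma$ to $\tau$ is $(-1)^{\dim\tau - \dim\sigma}$. For $f$ over $s<t$, we get
\begin{equation}\label{Eq mu simplices}
\mu(f) = \sum_{\sigma \in P_s} (-1)^{\dim \sigma} \sum_{\tau \,:\, (\sigma<\tau) \cong f} (-1)^{\dim \tau}.
\end{equation}
Fix $\sigma \in P_s$ and a point $x \in \sigma$, and let $U \subseteq X(\KK)$ be the open star of $\sigma$. Let $A \subseteq U$ be a nonempty closed subset that is a union of open simplices. Then $A$ is an open cone with vertex $x$, so $\chi_c(A)$ equals $1$ minus the Euler characteristic of the link of $x$ in $A$. Sullivan's theorem \cite{Sul} says that this Euler characteristic is zero for a complex analytic set and even for a real algebraic set. So $\chi_c(A)$ is $1$ in the first case and odd in the second.

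Let $\KK = \CC$. The class of $\sigma < \tau$ depends only on the connected component of $U \cap X_t$ that contains $\tau$. So it suffices to show that each component $Y$ has $\chi_c(Y) = 0$. An irreducible component of the analytic set $U \cap X_{\leq t}$ that is not contained in $X_{<t}$ meets $X_t$ in a connected dense subset. Hence the closure $A$ of $Y$ in $U$ is a union of irreducible components, and $A \setminus Y = A \cap X_{<t}$. Both $A$ and $A \setminus Y$ are closed analytic subsets that contain $x$ and are unions of open simplices. Therefore $\chi_c(Y) = 1 - 1 = 0$.

Let $\KK = \RR$. Sum \eqref{Eq mu simplices} over all classes with a given source and with target over $t$. Each $\sigma$ isomorphic to that source contributes $\pm\chi_c(U \cap X_t)$. This is even, because $\chi_c(U \cap X_{\leq t})$ and $\chi_c(U \cap X_{<t})$ are both odd.
\end{proof}

Write $\Aff_S(k)$ for the category of $S$-stratified affine varieties over a field $k$, with morphisms over $S$. The next lemma realises finite homotopy colimits in this category.

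\begin{Lemma}\label{Lem glue}
Let $Q$ be a finite poset and $V \colon Q \to \Aff_S(k)$ a diagram. There is a diagram $\widetilde V$ with a map to $V$ given by projections $\widetilde V_q = V_q \times \A^{n_q} \to V_q$, and a cocone $\widetilde V \to X$ in $\Aff_S(k)$, with the following property. If a functor $\Phi$ from $\Aff_S(k)$ to an $\infty$-category with finite colimits takes $\varnothing$ to an initial object and covers by two closed subvarieties to pushouts, then $\colim_Q \Phi(\widetilde V_q) \simeq \Phi(X)$.
\end{Lemma}

\begin{proof}
Given closed immersions $Z \to X'$ and $Z \to X''$ in $\Aff_S(k)$, their pushout is the spectrum of $\mathcal O(X') \times_{\mathcal O(Z)} \mathcal O(X'')$. It is the union of $X'$ and $X''$, which meet in $Z$. It is of finite type by the Artin--Tate lemma, and the stratifications glue.

We construct $\widetilde V$ by induction on $|Q|$, with two further requirements: the colimit $X_D$ of $\widetilde V$ over each downward closed subset $D$ exists, and $X_D \to X_{D'}$ is a closed immersion for $D \subseteq D'$. Let $q$ be maximal, and suppose $\widetilde V$ is constructed on $Q \setminus \{q\}$. The maps $\widetilde V_r \to V_r \to V_q$ for $r<q$ induce a map $X_{Q_{<q}} \to V_q$. Factor it through a closed immersion into some $\widetilde V_q = V_q \times \A^{n_q}$. For $q \in D$, we then have
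\begin{equation}\label{Eq latching}
X_D = X_{D \setminus \{q\}} \amalg_{X_{Q_{<q}}} \widetilde V_q,
\end{equation}
a pushout along closed immersions. Any inclusion of downward closed subsets can be obtained by adding one element $r$ at a time. Each such step is a pushout of the closed immersion $X_{Q_{<r}} \to \widetilde V_r$, so the requirements are met.

Colimits over $D$ in any $\infty$-category decompose as in \eqref{Eq latching}. Induction on $|D|$ now gives $\colim_D \Phi(\widetilde V_r) \simeq \Phi(X_D)$, and we take $X = X_Q$.
\end{proof}

\section{The algebraic half-line}

We begin with a homotopy theory in which zigzags of varieties can be treated as morphisms. For the moment, let $\sA$ be any essentially small category with a functor $\Pi \colon \sA \to \Str_S$. Extend $\Pi$ to $\PSh(\sA)$ by colimits.

\begin{Def}
A presheaf is \emph{finite} if it is the colimit of a diagram $K \to \sA \subseteq \PSh(\sA)$ with $K$ a finite simplicial set. We may take $K$ to be a finite poset, since it receives a cofinal map from one \cite[Var.\ 4.2.3.16]{HTT}.

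Let $W$ be the class of maps between finite presheaves that are inverted by $\Pi$, and let $L \colon \PSh(\sA) \to \sE$ be the Bousfield localisation at $W$. Then $\Pi$ factors through a colimit-preserving functor $\Pi \colon \sE \to \Str_S$. Write $\sE^{\mathrm f} \subseteq \sE$ for the full subcategory of objects equivalent to $LF$ with $F$ finite.
\end{Def}

\begin{Lemma}\label{Lem Ef}
The subcategory $\sE^{\mathrm f}$ is closed under finite colimits, and $\Pi$ is conservative on it.
\end{Lemma}

\begin{proof}
We first check that finite presheaves are closed under pushouts. The contravariant model structure on simplicial sets over $\sA$ presents $\PSh(\sA)$, with a diagram corresponding to its colimit \cite[Prop.\ 5.1.1.1]{HTT}. Filling right horns gives a fibrant replacement of a finite $K'$ that is a filtered union of finite right anodyne extensions $K' \to K''$. So any map between finite presheaves is represented by a map $K \to K''$ of finite simplicial sets over $\sA$. Passing to the mapping cylinder makes it a monomorphism, and then pushouts are computed in simplicial sets.

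Now let $F$ be a finite presheaf. The full subcategory of $\PSh(\sA)_{F/}$ on the maps $F \to F'$ in $W$ has an initial object and pushouts, so it is filtered. Let $F_\infty$ be the colimit of the $F'$. The map $F \to F_\infty$ is inverted by $L$.

We claim that $F_\infty$ is $W$-local. If $G \to G'$ is in $W$, so is its codiagonal $G' \amalg_G G' \to G'$. It therefore suffices to extend every map $G \to F_\infty$ over $G'$. As $G$ is compact, the map factors through some $F'$. Then $F \to F' \amalg_G G'$ is again in $W$, which provides the extension. This proves the claim, so $LF = F_\infty$.

Consequently, for finite $G$, every map $LG \to LF$ comes from a map $G \to F'$, for some $F \to F'$ in $W$. So a span in $\sE^{\mathrm f}$ lifts to a span of finite presheaves, and its pushout lies in $\sE^{\mathrm f}$. The initial object lies in $\sE^{\mathrm f}$ too. If $\Pi$ inverts $LG \to LF$, then $G \to F'$ is in $W$, so $LG \to LF$ is an equivalence.
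\end{proof}

\begin{Ex}\label{Ex chains}
For $\sA = \sd S$, the class $W$ contains the spine inclusions, so $\sE = \Str_S$. By Lemmas~\ref{Lem cellular} and~\ref{Lem Ef}, every finite object of $\Str_S$ is the colimit of a diagram $Q \to \sd S$ with $Q$ a finite poset.
\end{Ex}

Write $\Sp^1 \otimes Y$ for the colimit of the constant diagram $Y$ over $\Sp^1$. We call $Y \in \sE$ \emph{dominated} if $\Sp^1 \otimes Y \in \sE^{\mathrm f}$.

\begin{Lemma}\label{Lem Mather}
Retracts of objects of $\sE^{\mathrm f}$ are dominated. Dominated objects are closed under finite colimits, and $\Pi$ is conservative on them.
\end{Lemma}

\begin{proof}
The first statement is Mather's trick \cite{Mat}. For an endomorphism $\theta$, let $T(\theta)$ be the coequaliser of $\theta$ and the identity. Given $a \colon Y \to F$ and $b \colon F \to Y$, both $T(ba)$ and $T(ab)$ corepresent the functor taking $Z$ to the space of maps $u \colon Y \to Z$ and $v \colon F \to Z$ with homotopies $u \simeq va$ and $v \simeq ub$. So if $ba \simeq \id$ and $F \in \sE^{\mathrm f}$, then $\Sp^1 \otimes Y = T(\id) \simeq T(ab)$ lies in $\sE^{\mathrm f}$.

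The other statements follow from Lemma~\ref{Lem Ef}, because $\Sp^1 \otimes -$ preserves colimits and every map $u$ is a retract of $\Sp^1 \otimes u$.
\end{proof}

\begin{Par}\label{Par E}
From now on, $\sA = \Aff_S(\QQ)$ and $\Pi$ is the exit path category of the $\KK$-points. We write $\sE_S$ for the resulting localisation. By Lemmas~\ref{Lem Pi} and~\ref{Lem glue},
\begin{equation}\label{Eq rectify}
\text{for every } Y \in \sE_S^{\mathrm f}, \text{ there is } X \in \Aff_S(\QQ) \text{ with } \Pi(X) \simeq \Pi(Y).
\end{equation}
The product of stratified varieties extends to presheaves by colimits in each variable. Likewise, coarsening along $g \colon S \to T$ extends to a functor $g_!$ on presheaves. Both operations preserve finite presheaves and commute with $\Pi$. So $g_!$ preserves $W$, as does the product with a representable presheaf. Hence they descend to functors
\[
\times \colon \sE_S \times \sE_T \to \sE_{S \times T}, \qquad g_! \colon \sE_S \to \sE_T,
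\]
which preserve colimits in each variable and preserve the subcategories $\sE^{\mathrm f}$. We omit $L$ from the notation.
\end{Par}

\begin{Par}
Take $S = [1]$, and let $\mathbf 0$ be a point placed in the closed stratum. For $X \in \Aff_{[1]}(\QQ)$ with reduced closed stratum $X_0$, define the finite presheaf $c(X) = X \amalg_{X_0} \mathbf 0$. Define $c(\sC) = \sC \amalg_{\sC_0} \{0\}$ for $\sC \in \Str_{[1]}$ in the same way, so that $\Pi c \simeq c\, \Pi$. In terms of spans, $c$ replaces the closed stratum by a point, so it preserves pushouts.

Let $D_N$ be $\A^N$ with closed stratum the origin. Then $c(D_N) = D_N$, and $\Pi(D_N)$ is the left cone on the homotopy type of $\KK^N \setminus \{0\}$. Here the left cone on a space $A$ is $A^\triangleleft = c(A \times [1])$. Let $D_\infty = \colim_N D_N$ along the standard inclusions. Since $\KK^\infty \setminus \{0\}$ is contractible, $\Pi(D_\infty) = [1]$.

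We need two more varieties. The first is $M_N = \mn_!(D_N \times D_1)$, where $\mn \colon [1]^2 \to [1]$ is the minimum. This is $\A^N \times \A^1$ with open stratum $(\A^N \setminus \{0\}) \times \Gm$. The second is the affine quadric
\[
Q_N = \Big\{(x,y) \in \A^N \times \A^N \ \Big|\ \sum x_iy_i = 1\Big\}.
\]
The projection to $x$ makes it an affine bundle over $\A^N \setminus \{0\}$. Below, $Q_N$ and $\Gm$ have a single stratum, and a product with either of them is stratified by the other factor.
\end{Par}

\begin{Lemma}\label{Lem roof}
The maps $c(D_N \times \Gm) \to c(M_N) \leftarrow c(Q_N \times D_1)$ lie in $W$.
\end{Lemma}

\begin{proof}
For $\sC, \sD \in \Str_{[1]}$, put $\sC \odot \sD = c \mn_!(\sC \times \sD)$. By Lemma~\ref{Lem Pi}\ref{item Kunneth} and symmetry, it suffices to show that
\[
A^\triangleleft \odot (B \times \{1\}) \to A^\triangleleft \odot B^\triangleleft
\]
is an equivalence for all spaces $A$ and $B$.

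The functor $\odot$ preserves pushouts in each variable. It has value $\{0\}$ when one of its arguments lies entirely over $0$. Hence it inverts the map $\sC \to c(\sC)$ in either variable. So we may replace $A^\triangleleft$ and $B^\triangleleft$ by $A \times [1]$ and $B \times [1]$. The map in question is then obtained by applying $c(A \times B \times -)$ to
\[
[1] \times \{1\} \to \mn_!([1]^2).
\]
This is an equivalence. Indeed, $\mn \colon [1]^2 \to [1]$ has the diagonal as a fully faithful left adjoint, so it is a localisation and $\mn_!([1]^2) = [1]$.
\end{proof}

\begin{Prop}\label{Prop polar}
In $\sE_{[1]}$, the object $D_\infty$ is a retract of $D_1$. If $\KK = \RR$, then moreover $D_\infty \amalg_{\mathbf 0} D_\infty \simeq D_1$.
\end{Prop}

\begin{proof}
Embed $Q_N$ in $Q_{N+1}$ by $(x,y) \mapsto ((x,0),(y,1))$. This lies over the standard inclusion $\A^N \to \A^{N+1}$, so the maps of Lemma~\ref{Lem roof} commute with the transition maps.

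The embedding factors through $H_N = \{y_{N+1} = 1\} \subseteq Q_{N+1}$. Solving for $x_{N+1}$ shows that $H_N \cong \A^{2N}$. So the projections $c(H_N \times D_1) \to c(D_1) = D_1$ lie in $W$. Passing to the colimit gives
\begin{equation}\label{Eq polar}
\colim_N c(D_N \times \Gm) \simeq \colim_N c(Q_N \times D_1) \simeq \colim_N c(H_N \times D_1) \simeq D_1
\end{equation}
in $\sE_{[1]}$. The point $1 \in \Gm$ and the projection exhibit $D_N = c(D_N)$ as a retract of $c(D_N \times \Gm)$, compatibly in $N$. This proves the first statement.

The points $\pm 1$ give maps $D_N \amalg_{\mathbf 0} D_N \to c(D_N \times \Gm)$. If $\KK = \RR$, these lie in $W$, because $\{\pm 1\} \to \RR^\times$ is a homotopy equivalence. So the second statement also follows from \eqref{Eq polar}.
\end{proof}

\begin{Thm}\label{Thm section}
There is a colimit-preserving functor $e \colon \Str_S \to \sE_S$ with $\Pi \circ e \simeq \id$, which takes the following objects into $\sE_S^{\mathrm f}$:
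\begin{enumerate}
\item\label{item points} the points $\{s\}$;
\item\label{item circle} the products $\Sp^1 \times \sC$ with $\sC$ cellular;
\item\label{item V} if $\KK = \RR$, the objects $J \amalg_{\{s\}} J$ for edges $J = \{s<t\}$.
\end{enumerate}
\end{Thm}

\begin{proof}
For a chain $I$ and $N \geq 1$, let
\[
E_N(I) = \Big\{ (z_s)_{s \in I} \in \prod_{s \in I} \A^N \ \Big|\ \sum_{s \in I} \sum_{j=1}^N z_{s,j} = 1 \Big\},
\]
stratified by $z \mapsto \max\{s \mid z_s \neq 0\}$. Extension by zero makes this a functor of $I$ and $N$. Define $e \colon \sd S \to \sE_S$ by $e(I) = \colim_N E_N(I)$.

Write $I = \{s_0 < \cdots < s_n\}$. Let $g \colon [1]^n \to I \subseteq S$ take $\epsilon$ to $s_i$, where $i$ is the largest index with $\epsilon_i = 1$, and $i=0$ if there is none. Omitting the coordinate $z_{s_0,1}$ identifies $E_N(I)$ with $\A^{N-1} \times g_!(D_N^n)$, compatibly in $N$. Hence
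\begin{equation}\label{Eq e(I)}
e(I) \simeq g_!(D_\infty^n).
\end{equation}
For $n=0$, this is a point, which lies in $\sE_S^{\mathrm f}$. In general it is a retract of $g_!(D_1^n)$ by Proposition~\ref{Prop polar}, so it is dominated.

The map $g \colon [1]^n \to I$ has a fully faithful right adjoint, which takes $s_i$ to $(1,\ldots,1,0,\ldots,0)$ with $i$ ones. So $\Pi e(I) \simeq g_!([1]^n) \simeq I$. These equivalences are automatically natural in $I$, since the chains span a full subcategory of $\Str_S$ equivalent to the poset $\sd S$.

Extend $e$ to $\PSh(\sd S)$ by colimits. Then $\Pi \circ e$ is the localisation functor to $\Str_S$. So $e$ takes a spine inclusion to a map between dominated objects that is inverted by $\Pi$. By Lemma~\ref{Lem Mather}, this map is an equivalence. Thus $e$ descends to a colimit-preserving functor on $\Str_S$ with $\Pi \circ e \simeq \id$.

We have already seen \ref{item points}. For \ref{item circle}, the object $e(\sC)$ is dominated by Lemma~\ref{Lem Mather}, and $e(\Sp^1 \times \sC) = \Sp^1 \otimes e(\sC)$. For \ref{item V}, the equivalence \eqref{Eq e(I)} identifies $e(\{s\}) \to e(J)$ with $g_!(\mathbf 0 \to D_\infty)$. So $e(J \amalg_{\{s\}} J) \simeq g_!(D_1)$ by Proposition~\ref{Prop polar}.
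\end{proof}

\section{Realisation}

Let $\sR \subseteq \Str_S$ be the full subcategory of objects $\sC$ with $e(\sC) \in \sE_S^{\mathrm f}$. It is closed under finite colimits and contains the objects listed in Theorem~\ref{Thm section}. By \eqref{Eq rectify} and $\Pi \circ e \simeq \id$, every object of $\sR$ is of the form $\Pi(X)$ with $X \in \Aff_S(\QQ)$.

For a map $g \colon Y \to \sD$ in $\Str_S$ and a pointed space $M$, put
\[
\sD \vee_g M = \sD \amalg_Y (M \times Y).
\]
Up to equivalence under $\sD$, this depends only on the homotopy class of $g$. When $Y$ is an edge, that is the isomorphism class of the corresponding arrow. We say that $M$ is \emph{attached along $g$}.

\begin{Lemma}\label{Lem moves}
Let $J = \{s<t\}$ be an edge, let $\sD \in \Str_S$, and let $m \geq 1$.
\begin{enumerate}
\item\label{item round} Suppose $\sD'$ is obtained from $\sD \in \sR$ by attaching a cell $\Sp^{k-1} \times J \to J$ with characteristic map $g$. Then $\sD' \vee_g \Sp^{k+1} \in \sR$.
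\item\label{item cancel} For $g \colon J \to \sD$, we have $\sD \in \sR$ if and only if $\sD \vee_g (\Sp^m \vee \Sp^{m+1}) \in \sR$.
\item\label{item pair} Suppose $\KK = \RR$ and $g, g' \colon J \to \sD$ have isomorphic sources. If $\sD \vee_g \Sp^m \vee_{g'} \Sp^m \in \sR$, then $\sD \in \sR$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For \ref{item round}, form the pushout of
\[
\sD \longleftarrow \Sp^1 \times \Sp^{k-1} \times J \longrightarrow \Sp^1 \times J,
\]
where the left map is the projection followed by the attaching map. It lies in $\sR$ by Theorem~\ref{Thm section}\ref{item circle}. It is also the pushout of $\sD$ along $\Sp^{k-1} \times J \to (\Sp^{k-1} * \Sp^1) \times J$. The inclusion of $\Sp^{k-1}$ in the join $\Sp^{k-1} * \Sp^1 = \Sp^{k+1}$ factors up to homotopy through a point. So this pushout is $\sD' \vee_g \Sp^{k+1}$.

For \ref{item cancel}, let $M = (\Sp^1 \times \Sp^m)/(\Sp^1 \times *)$, which is equivalent to $\Sp^m \vee \Sp^{m+1}$ as a pointed space. Consider the diagram
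\[
\begin{tikzcd}
\Sp^1 \times J \ar{r}\ar{d} & \Sp^1 \times \Sp^m \times J \ar{r}\ar{d} & \Sp^1 \times J \ar{d} \\
\sD \ar{r} & \sD \vee_g M \ar{r} & \sD,
\end{tikzcd}
\]
whose rows compose to identities. The left square and the outer rectangle are pushouts, hence so is the right square. The top row lies in $\sR$, which gives both implications.

For \ref{item pair}, let $V = J \amalg_{\{s\}} J$. The arrows $g$ and $g'$ define a map $h \colon V \to \sD$. The functor $Y \mapsto \sD \amalg_Y (\Sp^m \times Y)$ takes colimits of objects over $\sD$ to colimits under $\sD$. Apply it to $V = (J \amalg J) \amalg_{\{s\} \amalg \{s\}} \{s\}$. We see that $\sD \vee_h \Sp^m$ is the pushout of $\sD \vee_g \Sp^m \vee_{g'} \Sp^m$ along the fold map
\[
(\Sp^m \vee \Sp^m) \times \{s\} \to \Sp^m \times \{s\}.
\]
So it lies in $\sR$ by Theorem~\ref{Thm section}\ref{item points}. Pushing out further along $\Sp^m \times V \to V$ gives $\sD$. Both $V$ and its finite colimit $\Sp^m \times V$ lie in $\sR$ by Theorem~\ref{Thm section}\ref{item V}, so $\sD \in \sR$.
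\end{proof}

\begin{Thm}\label{Thm main}
Let $\sC \in \Str_S$ be finite. Assume that it satisfies the condition of Theorem~\ref{thm C} if $\KK = \CC$, and that of Theorem~\ref{thm R} if $\KK = \RR$. Then $\sC \simeq \Pi(X)$ for some $X \in \Aff_S(\QQ)$.
\end{Thm}

Together with Proposition~\ref{Prop necessary}, this proves Theorems~\ref{thm C} and~\ref{thm R}.

\begin{proof}
We show that $\sC \in \sR$. Choose a cell filtration by Lemma~\ref{Lem cellular}, with edge cells as in \eqref{Eq mu cells}. Attaching a point cell preserves $\sR$. So induction on the cells, using Lemma~\ref{Lem moves}\ref{item round} for the edge cells, gives
\[
\sC \vee_{g_1} \Sp^{k_1+1} \vee_{g_2} \cdots \vee_{g_r} \Sp^{k_r+1} \in \sR.
\]
We now remove the spheres without leaving $\sR$. By Lemma~\ref{Lem moves}\ref{item cancel}, we may replace $\Sp^{m+2}$ by $\Sp^m$ for $m \geq 1$: first attach $\Sp^m \vee \Sp^{m+1}$, and then remove $\Sp^{m+1} \vee \Sp^{m+2}$. So we may assume that all spheres have dimension $1$ or $2$. Let $a_f$ and $b_f$ be the numbers of $1$-spheres and $2$-spheres attached along arrows isomorphic to $f$. By \eqref{Eq mu cells},
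\[
\mu(f) = b_f - a_f.
\]
If $\KK = \CC$, then $a_f = b_f$ for all $f$. So Lemma~\ref{Lem moves}\ref{item cancel} removes all the spheres.

Let $\KK = \RR$. Fix an object $x$ over $s$ and an element $t>s$, and consider the classes $f$ with source isomorphic to $x$ and target over $t$. By hypothesis, $\sum a_f$ and $\sum b_f$ have the same parity. If both are odd, attach $\Sp^1 \vee \Sp^2$ along one of these arrows to make them even. Then Lemma~\ref{Lem moves}\ref{item pair} removes the spheres in pairs of equal dimension. Doing this for all $x$ and $t$ gives $\sC \in \sR$.
\end{proof}

\begin{Cor}\label{Cor links}
Let $Z \leftarrow M \to U$ be maps of finite complexes. The following are equivalent:
\begin{enumerate}
\item There is a complex variety $X$ with a closed subvariety $X_0$ such that the diagram formed by $X_0$, its link, and $X \setminus X_0$ is equivalent to $Z \leftarrow M \to U$.
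\item Every component of $M$ has Euler characteristic $0$.
\end{enumerate}
\end{Cor}

\begin{proof}
Combine Theorem~\ref{thm C} with Example~\ref{Ex two strata} and the description of the link in \ref{Par exit}.
\end{proof}

\begin{Cor}
Let $\sC \in \Str_S$ be finite. Then $\Sp^1 \times \sC$ is the exit path $\infty$-category of a complex variety. For every $n \geq 1$, there is also a complex variety $X$ such that $\Pi(X)$ and $\sC$ have the same homotopy $n$-category.
\end{Cor}

\begin{proof}
The first statement follows from Theorem~\ref{Thm section}\ref{item circle} and Lemma~\ref{Lem cellular}. For the second, start from the object of $\sR$ in the first step of the proof of Theorem~\ref{Thm main}. Running the replacement of spheres backwards, we can give them all dimension $m>n$. The homotopy $n$-category functor is a left adjoint and inverts $J \to \Sp^m \times J$, so it is unchanged by attaching these spheres.
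\end{proof}

\begin{Par}
We finish with fundamental categories. For an $S$-stratified variety $X$ over an algebraically closed field $k$, let $\Sh^t_S(X)$ be the category of $S$-constructible \'etale sheaves of finite sets that are tame on each stratum. Here \emph{tame} means that the pullback to every smooth curve mapping to the stratum is tamely ramified at infinity \cite{KS}. If the strata are connected, $\Pi_1^t(X,S)$ is the category of stalk functors $\Sh^t_S(X) \to \Fin$ at one geometric point in each stratum \cite{vDdB}. In characteristic $0$ it equals $\Pi_1^\et(X,S)$.

Similarly, the \emph{profinite completion} of a category $C$ with finitely many objects is the category of evaluation functors $\Fun(C,\Fin) \to \Fin$, with its profinite topology.
\end{Par}

\begin{Lemma}\label{Lem flag}
For a chain $I$, let $Y = E_2(I)_k \times \A^n$. Then pullback along the stratification $Y \to I$ is an equivalence $\Fun(I,\Fin) \to \Sh^t_S(Y)$.
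\end{Lemma}

\begin{proof}
Every nonempty stratum is an affine space or of the form $(\A^2 \setminus \{0\}) \times \A^m$. A tame cover of it extends over affine space by purity of the branch locus, and is tame along the hyperplane at infinity \cite[Thm.\ 4.4]{KS}. It is trivial on a line, hence trivial by the tame Lefschetz theorem \cite[Thm.\ 1.1]{EK}. So $\Sh^t_S(Y)$ consists of the sheaves that are constant and finite on each stratum.

We argue by induction on $|I|$, the case $|I|=1$ being clear. Let $t = \max I$, let $j$ be the inclusion of the open stratum $Y_t$, and let $i$ be the inclusion of its complement $E_2(I \setminus \{t\})_k \times \A^n$. As $Y$ is normal and $Y_t$ is dense, $j_*\underline A = \underline A$ for every finite set $A$. By glueing and the induction hypothesis, an object of $\Sh^t_S(Y)$ consists of a functor $F \colon I \setminus \{t\} \to \Fin$, a finite set $A$, and a map from $F$ to the constant functor $i^*j_*\underline A = A$. This is the same as a functor $I \to \Fin$, and morphisms match in the same way.
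\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm tame}]
A finite presentation of $C$ gives a finite simplicial set $K$ over $S$ with homotopy category $C$. Then $\sC = \langle K \rangle$ also has homotopy category $C$. By Example~\ref{Ex chains}, we have $\sC = \colim_{q \in Q} I_q$ for a finite poset $Q$ and chains $I_q$. Apply Lemma~\ref{Lem glue} to $V_q = E_2(I_q)_k$ to get a variety $X$. Taking $\Phi$ to be the set of components of the stratum over $s$ gives $\pi_0(X_s) = \pi_0(\sC_s)$, which is a point.

The functor $\Sh^t_S$ takes covers by two closed subvarieties to pullbacks of categories. Indeed, \'etale sheaves and finite \'etale covers glue along finite closed covers \cite[Exp.\ VIII, Thm.\ 9.4]{SGA4}. Tameness can be checked on the two pieces, since a connected smooth curve maps into one of them. So Lemmas~\ref{Lem glue} and~\ref{Lem flag} give
\[
\Sh^t_S(X) \simeq \lim_{q} \Fun(I_q,\Fin) \simeq \Fun(\sC,\Fin) = \Fun(C,\Fin).
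\]
This equivalence takes the stalk at a geometric point of $X_s$ to evaluation at the object over $s$, which proves the first statement.

Conversely, let $X$ be a complex variety with connected strata. By Riemann existence and the comparison theorem for direct images \cite[Exp.\ XVI, Thm.\ 4.1]{SGA4}, the $S$-constructible sheaves of finite sets on $X_\et$ and on $X(\CC)$ agree. The latter are the functors $\Pi(X) \to \Fin$. By \eqref{Eq triangulation}, the homotopy category of $\Pi(X)$ is a localisation of a finite poset, so it is finitely presented. Take $C$ to be a skeleton of it.
\end{proof}

{\footnotesize
\begin{thebibliography}{SGA4}
\setlength{\itemsep}{0pt}

\bibitem[AK]{AK} S.~Akbulut and H.~King, \emph{Topology of real algebraic sets}. MSRI Publ.\ 25, Springer, 1992.

\bibitem[Asi]{Asi} D.~Asimov, \emph{Round handles and non-singular Morse--Smale flows}. Ann.\ of Math.\ 102 (1975).

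\bibitem[BGH]{BGH} C.~Barwick, S.~Glasman, and P.~Haine, \emph{Exodromy}. arXiv:1807.03281.

\bibitem[EK]{EK} H.~Esnault and L.~Kindler, \emph{Lefschetz theorems for tamely ramified coverings}. Proc.\ Amer.\ Math.\ Soc.\ 144 (2016).

\bibitem[HA]{HA} J.~Lurie, \emph{Higher algebra}. 2017.

\bibitem[Hai]{Hai} P.~J.~Haine, \emph{On the homotopy theory of stratified spaces}. arXiv:1811.01119.

\bibitem[Hir]{Hir} H.~Hironaka, \emph{Triangulations of algebraic sets}. In: Algebraic geometry (Arcata 1974), Proc.\ Sympos.\ Pure Math.\ 29, 1975.

\bibitem[HPT]{HPT} P.~J.~Haine, M.~Porta, and J.-B.~Teyssier, \emph{Exodromy beyond conicality}. arXiv:2401.12825.

\bibitem[HTT]{HTT} J.~Lurie, \emph{Higher topos theory}. Ann.\ of Math.\ Stud.\ 170, 2009.

\bibitem[KK]{KK} M.~Kapovich and J.~Koll\'ar, \emph{Fundamental groups of links of isolated singularities}. J.~Amer.\ Math.\ Soc.\ 27 (2014).

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Links of complex analytic singularities}. arXiv:1209.1754.

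\bibitem[KS]{KS} M.~Kerz and A.~Schmidt, \emph{On different notions of tameness in arithmetic geometry}. Math.\ Ann.\ 346 (2010).

\bibitem[Mat]{Mat} M.~Mather, \emph{Counting homotopy types of manifolds}. Topology 4 (1965).

\bibitem[MP]{MP} C.~McCrory and A.~Parusi\'nski, \emph{Algebraically constructible functions}. Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 30 (1997).

\bibitem[MV]{MV} F.~Morel and V.~Voevodsky, \emph{$\A^1$-homotopy theory of schemes}. Publ.\ Math.\ IH\'ES 90 (1999).

\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck, and J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}. Lecture Notes in Math.\ 269, 270, 305.

\bibitem[Sim]{Sim} C.~Simpson, \emph{Local systems on proper algebraic $V$-manifolds}. arXiv:1010.3363.

\bibitem[Sul]{Sul} D.~Sullivan, \emph{Combinatorial invariants of analytic spaces}. In: Proceedings of Liverpool Singularities Symposium I, Lecture Notes in Math.\ 192, 1971.

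\bibitem[Tho]{Tho} R.~W.~Thomason, \emph{The classification of triangulated subcategories}. Compositio Math.\ 105 (1997).

\bibitem[vDdB]{vDdB} R.~van Dobben de Bruyn, \emph{Grothendieck Galois theory and \'etale exodromy}. arXiv preprint, October 2024.

\bibitem[Vol]{Vol} M.~Volpe, \emph{Finiteness and finite domination in stratified homotopy theory}. arXiv:2412.04745.

\end{thebibliography}}

\end{document}
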